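\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Sn}{\mathbb{S}^{n}}

\begin{document}
\title[Constant $Q$ curvature under a negative lower bound]{Constant $Q$ curvature under a negative lower bound in dimension at least $5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a compact Riemannian manifold of dimension $n\geq 5$ with Yamabe invariant $Y>0$. We find a conformal metric with constant $Q$ curvature and positive scalar curvature whenever the $L^{n/4}$ norm of the negative part of $Q$ is at most $Y^{2}/(100n^{3})$. In terms of the Sobolev constant $Y_{4}$ of the Paneitz operator, a conformal metric with constant $Q$ curvature exists whenever $Y_{4}>-\kappa_{n}Y^{2}$. We prove that the optimal constant satisfies $n^{2}\kappa_{n}\to 4\pi^{2}$. If the scalar curvature is also required to be positive, the limit is $\pi^{2}$.
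\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $(M,g)$ be a smooth compact connected Riemannian manifold without boundary, of dimension $n\geq 5$, with scalar curvature $R$ and Ricci tensor $Rc$. Put
\[
J=\frac{R}{2(n-1)},\qquad A=\frac{1}{n-2}(Rc-Jg).
\]
The $Q$ curvature and the Paneitz operator (\cite{B,P}) are
\begin{align}
Q&=-\Delta J-2|A|^{2}+\frac{n}{2}J^{2},\\
P\varphi&=\Delta^{2}\varphi+\operatorname{div}\big(4A(\nabla\varphi)-(n-2)J\nabla\varphi\big)+\frac{n-4}{2}Q\varphi .
\end{align}
We write $p=\frac{n+4}{n-4}$. If $\wt g=u^{\frac{4}{n-4}}g$, then $P_{\wt g}\varphi=u^{-p}P_{g}(u\varphi)$. Hence $\wt g$ has constant $Q$ curvature exactly when
\begin{equation}\label{main}
Pu=\lambda u^{p},\qquad u\in C^{\infty}(M),\quad u>0,
\end{equation}
for some $\lambda\in\mathbb{R}$. Let $E(\varphi,\psi)=\int_{M}P\varphi\cdot\psi\,d\mu$, extended to $H^{2}(M)$, and let $E(\varphi)=E(\varphi,\varphi)$. The Yamabe invariant and its fourth order counterpart are
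\begin{equation}
Y(g)=\inf_{\varphi\neq0}\frac{\int_{M}\big(\frac{4(n-1)}{n-2}|\nabla\varphi|^{2}+R\varphi^{2}\big)d\mu}{\|\varphi\|_{\frac{2n}{n-2}}^{2}},\qquad
Y_{4}(g)=\inf_{\varphi\neq0}\frac{E(\varphi)}{\|\varphi\|_{p+1}^{2}}.
\end{equation}
Here $\|\cdot\|_{q}$ is the $L^{q}$ norm. Both numbers depend only on the conformal class.

The difficult requirement in (\ref{main}) is $u>0$. Qing and Raske \cite{QR} solved the equation on a class of locally conformally flat manifolds. Gursky and Malchiodi \cite{GM} solved it when $R\geq0$, $Q\geq0$ and $Q\not\equiv0$, by proving a maximum principle for $P$. Hang and Yang (\cite{HY1} and \cite[Theorems 1.1 and 1.2]{HY2}) then obtained the following result, which we will use.
\begin{itemize}
\item[(HY)] \emph{If $Y(g)>0$, $Q\geq0$ and $Q\not\equiv0$, then some conformal metric has $Q$ curvature $1$. If in addition $Y_{4}(g)>0$, then $Y_{4}(g)$ is attained, and every minimizer is smooth and nowhere zero.}
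\end{itemize}
Recently Li \cite{Li} showed that the first hypotheses of (HY) already imply $R>0$ and $Y_{4}(g)>0$. He also showed that $Y(g)>0$ and $Y_{4}(g)>0$ give a conformal metric with $R>0$ and $Q>0$, which Gursky, Hang and Lin \cite{GHL} had proved for $n\geq6$. Hang \cite{H} added that, when $Y(g)>0$, there is always a conformal metric with $R>0$ whose $Q$ curvature has the sign of $Y_{4}(g)$. Together these results solve (\ref{main}) when $Y(g)>0$ and $Y_{4}(g)\geq0$. They do not give constant $Q$ curvature when $Y_{4}(g)<0$.

Our first theorem replaces the sign condition on $Q$ by an integral bound for $Q^{-}=\max\{-Q,0\}$, with a constant depending only on the dimension.

\begin{theorem}\label{thm1}
Suppose $n\geq5$, $Y(g)>0$ and
\begin{equation}\label{hypQ}
\|Q^{-}\|_{\frac n4}\leq\frac{Y(g)^{2}}{100\,n^{3}}.
\end{equation}
Then the operator $P-\frac{n-4}{2}Q$ is nonnegative, its kernel consists of the constants, and there is a conformal metric with constant $Q$ curvature and positive scalar curvature.
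\end{theorem}

The conformally invariant form of this result also describes the minimizers.

\begin{theorem}\label{thm2}
Suppose $n\geq5$, $Y(g)>0$ and
\begin{equation}\label{hypY}
Y_{4}(g)\geq-\frac{n-4}{200\,n^{3}}\,Y(g)^{2}.
\end{equation}
\begin{enumerate}
\item $Y_{4}(g)$ is attained. Every minimizer $u$ is smooth and nowhere zero, and $|u|^{\frac{4}{n-4}}g$ has constant $Q$ curvature and positive scalar curvature.
\item If $Y_{4}(g)\leq0$, then up to scaling the conformal class contains exactly one metric with constant $Q$ curvature.
\end{enumerate}
\end{theorem}

\begin{remark}
The two theorems show that, when $Y(g)>0$, condition (\ref{hypY}) holds if and only if some conformal metric satisfies (\ref{hypQ}). A condition of similar shape appears in dimension $4$. There Gursky and Viaclovsky \cite{GV}, extending \cite{G}, proved $P\geq0$ when $Y(g)>0$ and the total $Q$ curvature exceeds a certain negative multiple of $Y(g)^{2}$.
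\end{remark}

One would like to know how far (\ref{hypY}) can be relaxed. Let $\kappa_{n}$ be the supremum of all $\kappa$ such that every compact $(M^{n},g)$ with
\[
Y(g)>0,\qquad Y_{4}(g)\geq-\kappa\,Y(g)^{2}
\]
has a conformal metric with constant $Q$ curvature. Define $\kappa_{n}^{*}$ in the same way, asking also that this metric have positive scalar curvature. We determine both constants to leading order.

\begin{theorem}\label{thm3}
For every $n\geq5$ we have $0<\kappa_{n}^{*}\leq\kappa_{n}<\infty$. Moreover
\begin{equation}
\lim_{n\to\infty}n^{2}\kappa_{n}=4\pi^{2},\qquad\lim_{n\to\infty}n^{2}\kappa_{n}^{*}=\pi^{2}.
\end{equation}
\end{theorem}

The upper bounds come from metrics of positive scalar curvature on the sphere. They show that a lower bound on $Y_{4}$ is really needed, so the general existence statement in the preprint \cite{Ra} cannot hold. They also show that the order $n^{-3}$ in (\ref{hypQ}) is optimal (Remark \ref{order}). The number $100$ has not been optimized, and we do not know the exact value of $\kappa_{n}$ for any fixed $n$.

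As in \cite{GM}, we read the formula for $Q$ as a second order inequality for the scalar curvature. When $Q$ is negative the pointwise maximum principle gives no information, and we use two other arguments. To pass from (\ref{hypQ}) to (\ref{hypY}), we compare $g$ with the solution of an obstacle problem for the conformal Laplacian. This solution takes the place of the scalar flat comparison metrics of \cite{HY1}. To solve (\ref{main}), we minimize the energy under two-sided constraints on the scalar curvature (compare the infimum over metrics with $R>0$ in \cite{GHL}). The scalar curvature of the minimizer is a truncation of a function $K$ that still satisfies the second order inequality. An estimate for $K$ then shows that the lower constraint is never reached.

Section \ref{sec2} contains the obstacle argument and the estimate for $K$. In Section \ref{sec3} we solve (\ref{main}) and prove Theorems \ref{thm1} and \ref{thm2} and the lower bounds in Theorem \ref{thm3}. Section \ref{sec4} gives the examples which prove the upper bounds.

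\section{Some preliminary estimates}\label{sec2}

\subsection{Notation and basic identities}
In Sections \ref{sec2} and \ref{sec3} we always assume $n\geq5$ and $Y(g)>0$. Set
\[
S=\frac{n-2}{2}J,\quad L=-\Delta+S,\quad B=A-\frac{J}{n}g,\quad y=\frac{n-2}{4(n-1)}Y(g),
\]
and let $a=\frac{n+2}{n}$, $\theta=\frac{n-4}{n-2}$. We write conformal metrics as $v^{\frac{4}{n-2}}g=u^{\frac{4}{n-4}}g$ with $u=v^{\theta}$. Then $L_{v^{4/(n-2)}g}\,\varphi=v^{-\frac{n+2}{n-2}}L(v\varphi)$. For every metric in the class,
\begin{gather}
\frac{n-2}{2}Q=-\Delta S+aS^{2}-(n-2)|B|^{2},\label{QS}\\
\int_{M}\big(|\nabla\psi|^{2}+S\psi^{2}\big)d\mu\geq y\|\psi\|_{\frac{2n}{n-2}}^{2}.\label{Sob}
\end{gather}
Let $E_{0}$ be the bilinear form of $P-\frac{n-4}{2}Q$, so that
\[
E_{0}(\varphi)=\int_{M}\big((\Delta\varphi)^{2}-4A(\nabla\varphi,\nabla\varphi)+2S|\nabla\varphi|^{2}\big)d\mu .
\]
By (\ref{QS}),
\begin{equation}\label{weakE}
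E(\varphi,\psi)=E_{0}(\varphi,\psi)+\theta\int_{M}\Big(-S\Delta(\varphi\psi)+\big(aS^{2}-(n-2)|B|^{2}\big)\varphi\psi\Big)d\mu .
\end{equation}
Bochner's formula reads $\int(\Delta\varphi)^{2}=\int|\nabla^{2}\varphi|^{2}+(n-2)A(\nabla\varphi,\nabla\varphi)+J|\nabla\varphi|^{2}$. Using it to eliminate $A$, as in \cite{XY}, and dropping the term $\frac{n-6}{n-2}\int(\Delta\varphi)^{2}$, we get
\begin{equation}\label{B6}
E_{0}(\varphi)\geq\frac{4}{n-2}\int_{M}\Big(|\nabla^{2}\varphi|^{2}+\Big(\frac{n-2}{2}+\frac{2}{n-2}\Big)S|\nabla\varphi|^{2}\Big)d\mu\qquad(n\geq6).
\end{equation}
Using it to eliminate $\Delta\varphi$, we get
\begin{equation}\label{B5}
E_{0}(\varphi)=\int_{M}\Big(|\nabla^{2}\varphi|^{2}-B(\nabla\varphi,\nabla\varphi)+\frac{38}{15}S|\nabla\varphi|^{2}\Big)d\mu\qquad(n=5).
\end{equation}
If $\|S^{-}\|_{\frac n2}\leq\frac yn$ and $\beta\geq1$, then Kato's inequality, (\ref{Sob}) and H\"older's inequality give
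\begin{equation}\label{Kato}
\int_{M}\big(|\nabla^{2}\varphi|^{2}+\beta S|\nabla\varphi|^{2}\big)d\mu\geq\frac{n+1-\beta}{n}\,y\,\|\nabla\varphi\|_{\frac{2n}{n-2}}^{2}.
\end{equation}

We will also use positive conformal factors in $X=\bigcap_{q<\infty}W^{2,q}(M)$. The curvature of such a metric $\wt g=u^{\frac{4}{n-4}}g$ lies in every $L^{q}$, $q<\infty$, and we define $\wt E$ on $X\times X$ by (\ref{weakE}). By smooth approximation, $\wt E(\varphi,\psi)=E(u\varphi,u\psi)$, and (\ref{B6})--(\ref{Kato}) remain true for $\varphi\in X$. Inequality (\ref{Sob}) remains true on $H^{1}$ even if the factor is only in $W^{2,q}$ for one $q>\frac n2$.

\subsection{Positivity of $P-\frac{n-4}{2}Q$}

\begin{proposition}\label{pos}
If $\|Q^{-}\|_{\frac n4}\leq\frac{Y(g)^{2}}{3n^{3}}$, then $E_{0}(\varphi)>0$ for every nonconstant $\varphi\in H^{2}(M)$. If $Q\geq0$, then also $R>0$.
\end{proposition}

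For $Q\geq0$, $Q\not\equiv0$, the positivity of $R$ and of $P$ is Li's theorem \cite{Li}. The proof below does not use it.

\begin{proof}
Since $16(n-1)^{2}<18n(n-2)$, we can choose a smooth function $W$ with
\[
W>\frac{n-2}{2}Q^{-},\qquad\|W\|_{\frac n4}\leq\frac{3y^{2}}{n^{2}}.
\]

\emph{Step 1. A comparison metric.} We construct $v,k\in X$, with $v\geq1$ and $k>0$, such that for $\wh g=v^{\frac{4}{n-2}}g$, $\wh W=v^{-\frac{8}{n-2}}W$ and $\Omega=\{v>1\}$,
\begin{gather}
\wh S\geq-k\ \text{ on }M,\qquad\wh S=-k\ \text{ on }\Omega,\qquad\wh Lk=\frac2nk^{2}+\wh W,\label{comp}\\
\|k\|_{L^{n/2}(\wh g)}\leq\frac{n}{3y}\|W\|_{\frac n4}\leq\frac yn.\label{ksmall}
\end{gather}

Let $\gamma(r)=\frac{4r}{(r+1)^{2}}\leq1$ and $r_{0}=\frac{n-4}{2}$. Then $\gamma(r_{0})=\frac{8(n-4)}{(n-2)^{2}}>\frac4n$. Fix $r_{1}>r_{0}$ with $\gamma(r_{1})>\frac4n$, put $q_{1}=\frac{n(r_{1}+1)}{n-2}>\frac n2$, and fix $q\in(\frac n2,q_{1})$. Consider the closed convex set
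\[
\mathcal K=\Big\{\sigma\in L^{q}(M):\sigma\geq0,\ \|\sigma\|_{\frac n2}\leq\frac yn\Big\}.
\]
For $\sigma\in\mathcal K$, let $v$ minimize the coercive form $\int(|\nabla v|^{2}+(S+\sigma)v^{2})d\mu$ among $H^{1}$ functions $v\geq1$. Let $v_{0}\geq1$ be a fixed first eigenfunction of $L$. The comparison principle and the Lewy--Stampacchia inequality for the obstacle problem (see \cite{KS}) give
\[
1\leq v\leq v_{0},\qquad0\leq(L+\sigma)v\leq(S+\sigma)^{+}.
\]
Thus $v\in W^{2,q}$, and $(L+\sigma)v=0$ on $\{v>1\}$.

By (\ref{Sob}), $L-\frac2n\sigma\geq(1-\frac{2}{n^{2}})L$. Hence
\[
\Big(L-\frac2n\sigma\Big)z=v^{\frac{n-6}{n-2}}W
\]
has a unique solution $z\in W^{2,q}$. It is nonnegative by coercivity, and then positive because $Lz>0$. Both $v$ and $z$ are bounded in $H^{1}$ independently of $\sigma\in\mathcal K$, and they depend continuously on $\sigma$ in that norm. Put
\[
k=\frac zv,\qquad\wh\sigma=v^{-\frac{4}{n-2}}\sigma,\qquad\Phi(\sigma)=v^{\frac{4}{n-2}}k.
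\]
Then $\wh S\geq-\wh\sigma$, with equality on $\{v>1\}$, and $\wh Lk=\frac2n\wh\sigma k+\wh W$. Multiply the last equation by $k^{r}$, where $r\in\{r_{0},r_{1}\}$. With $\psi=k^{\frac{r+1}{2}}$, and all integrals and norms taken in $\wh g$,
\begin{align*}
\int\wh Wk^{r}&\geq\gamma(r)\int\big(|\nabla\psi|^{2}+\wh S\psi^{2}\big)-\Big(1-\gamma(r)+\frac2n\Big)\int\wh\sigma\psi^{2}\\
&\geq\frac{3y}{n}\|k\|_{\frac{n(r+1)}{n-2}}^{r+1}.
\end{align*}
For $r=r_{0}$, H\"older's inequality yields (\ref{ksmall}), that is, $\|\Phi(\sigma)\|_{L^{n/2}(g)}\leq\frac yn$. For $r=r_{1}$, since $1\leq v\leq v_{0}$, we get a uniform $L^{q_{1}}$ bound for $\Phi(\sigma)$.

The $H^{1}$ bounds make $\Phi(\mathcal K)$ precompact for convergence in measure, hence precompact in $L^{q}$. In the same way $\Phi:\mathcal K\to\mathcal K$ is continuous. Schauder's theorem gives a fixed point, at which $\wh\sigma=k$. There $\sigma$ is bounded, so $v,k\in X$, and (\ref{comp}) holds.

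\emph{Step 2. The comparison metric equals $g$.} Let $w=v^{-\theta}\in(0,1]$ and $\zeta=w(1-w)$. By conformal covariance,
\[
\wh E(w,1-w)=E(1,v^{\theta}-1)\geq-\theta\int W(v^{\theta}-1)d\mu=-\theta\int\wh W\zeta\,d\wh\mu .
\]
Both $\zeta$ and $\wh\Delta\zeta$ vanish almost everywhere outside $\Omega$. On $\Omega$, (\ref{comp}) says $\wh S=-k$ and $\wh\Delta k+ak^{2}=-\wh W$. Hence
\[
\int\big(-\wh S\wh\Delta\zeta+a\wh S^{2}\zeta\big)d\wh\mu=\int\big(k\wh\Delta\zeta+ak^{2}\zeta\big)d\wh\mu=-\int\wh W\zeta\,d\wh\mu .
\]
Since $\wh E_{0}(w,1-w)=-\wh E_{0}(w)$, formula (\ref{weakE}) now gives
\begin{equation}\label{key}
\wh E_{0}(w)+(n-4)\int|\wh B|^{2}\zeta\,d\wh\mu\leq0 .
\end{equation}
If $n\geq6$, then (\ref{B6}), (\ref{Kato}) and (\ref{ksmall}) show that $w$ is constant.

If $n=5$, we work in $\wh g$ and let $f(t)=\frac{2t-1}{t(1-t)+\varepsilon}$ with $\varepsilon>0$. Then $f'(w)=f(w)^{2}+\frac{2}{\zeta+\varepsilon}$. The tensor $|\nabla w|^{2}\wh g+2\,dw\otimes dw$ has norm $\sqrt{13}\,|\nabla w|^{2}$. Integrating the divergence of $f(w)|\nabla w|^{2}\nabla w$, we find
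\[
\int f'(w)|\nabla w|^{4}\leq\int f(w)^{2}|\nabla w|^{4}+\frac{13}{4}\int|\nabla^{2}w|^{2}.
\]
So $\int\frac{|\nabla w|^{4}}{\zeta+\varepsilon}\leq\frac{13}{8}\int|\nabla^{2}w|^{2}$. Using Young's inequality and letting $\varepsilon\to0$, we get
\[
\int|\wh B||\nabla w|^{2}\leq\int|\wh B|^{2}\zeta+\frac{13}{32}\int|\nabla^{2}w|^{2}.
\]
By (\ref{B5}), the left side of (\ref{key}) is at least $\frac12\int(|\nabla^{2}w|^{2}+\frac{76}{15}\wh S|\nabla w|^{2})$. As $\frac{76}{15}<6$, (\ref{Kato}) again shows that $w$ is constant.

If the constant $v$ were larger than $1$, we would have $\Omega=M$ and $\wh S<0$, contrary to $Y(g)>0$. Thus $v=1$, the function $k$ is smooth, and $S\geq-k$.

\emph{Step 3. Conclusion.} For $n\geq6$ the first assertion follows from (\ref{B6}), (\ref{Kato}) and (\ref{ksmall}). For $n=5$ we adapt a device from \cite{G,GM}. Let $h=S+k\geq0$. By (\ref{QS}) and (\ref{comp}),
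\[
-\Delta h+\frac75Sh=3|B|^{2}+\frac25kh+\frac32Q+W>3|B|^{2}.
\]
In particular $h$ has no zero. Multiplying by $\psi^{2}/h$, with $\psi=|\nabla\varphi|$, gives
\[
\int\frac{3|B|^{2}}{h}\psi^{2}\leq\int\Big(|\nabla\psi|^{2}+\frac75S\psi^{2}\Big).
\]
Since $|B|\leq\frac{3|B|^{2}}{2h}+\frac h6$, it follows from (\ref{B5}), (\ref{Sob}) and (\ref{ksmall}) that
\[
E_{0}(\varphi)\geq\int\Big(\frac12|\nabla\psi|^{2}+\frac53S\psi^{2}-\frac16k\psi^{2}\Big)\geq\Big(\frac12-\frac{4}{15}\Big)y\|\psi\|_{\frac{10}{3}}^{2}.
\]

Finally, if $Q\geq0$, we may take $W$ to be an arbitrarily small constant. Then (\ref{ksmall}) gives $S\geq0$. Since $S\not\equiv0$, the strong maximum principle applied to (\ref{QS}) gives $S>0$.
\end{proof}

\subsection{A pointwise estimate from the Yamabe invariant}
In this subsection $\wt g$ is a conformal metric with factor in $X$ and volume $V$, and $K\in X$. We assume
\begin{equation}\label{standing}
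yV^{-\frac2n}\geq Z,\qquad\wt S\leq K^{+},
\end{equation}
where $Z>0$ is a constant. The next lemma is proved by Moser iteration. For Theorem \ref{thm3} it is essential to keep the correct leading constant.

\begin{lemma}\label{Moser}
Let $f>0$ be continuous and piecewise $C^{1}$ on $\mathbb R$, let $0<\ell<Z$, and put $\Psi(t)=\int_{t}^{\ell}\frac{d\tau}{f(\tau)}$. Suppose $-f'\Psi\leq d$ on $(-\infty,\ell)$, where $d\geq0$. If (\ref{standing}) holds and $\wt\Delta K\leq f(K)$, then
\begin{equation}\label{sup}
\Psi(\min K)\leq\frac{n}{8(Z-\ell)}(1+\delta)\Big(1+\frac1\delta\Big)^{\delta},\qquad\delta=\frac{8(d+1)}{n}.
\end{equation}
\end{lemma}

\begin{proof}
All integrals are with respect to the probability measure $V^{-1}\wt\mu$. Let $\psi=\Psi(K)^{+}$ and $H=\max\psi$. We may assume $H>0$. For $q\geq2d+1$, multiplying the inequality for $K$ by $\psi^{q}/f(K)$ gives
\[
(q-d)\int\psi^{q-1}|\nabla\psi|^{2}\leq\int\big(q+f'(K)\psi\big)\psi^{q-1}|\nabla\psi|^{2}\leq\int\psi^{q}.
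\]
Let $\nu=\frac{n}{n-2}$. Since $\wt S\leq\ell$ where $\psi>0$, (\ref{Sob}) gives
\[
\int\big|\nabla\psi^{\frac{q+1}{2}}\big|^{2}\geq(Z-\ell)\Big(\int\psi^{\nu(q+1)}\Big)^{1/\nu}.
\]
Also $\frac{(q+1)^{2}}{q-d}\leq q+2d+3$. Hence $I(q)=\int(\psi/H)^{q}\leq1$ satisfies
\begin{equation}\label{iter}
I\big(\nu(q+1)\big)^{1/\nu}\leq\frac{q+2d+3}{4(Z-\ell)H}\,I(q).
\end{equation}
Let $q_{0}=2d+1$, $q_{j+1}=\nu(q_{j}+1)$ and $x_{j}=\nu^{-j}$. Then $q_{j}+\frac n2=(q_{0}+\frac n2)/x_{j}$, so
\[
q_{j}+2d+3\leq\frac n2\cdot\frac{1+\delta-x_{j}}{x_{j}}.
\]
Since $I(q)^{1/q}\to1$, we have $x_{j}\log I(q_{j})\to0$. Take the logarithm of (\ref{iter}) at $q_{j}$, multiply by $\frac2nx_{j}=x_{j}-x_{j+1}$, and sum over $j$. The terms containing $I$ telescope, and $\log I(q_{0})\leq0$. Therefore
\[
\log\frac{8(Z-\ell)H}{n}\leq\sum_{j\geq0}(x_{j}-x_{j+1})\log\frac{1+\delta-x_{j}}{x_{j}}\leq\int_{0}^{1}\log\frac{1+\delta-x}{x}\,dx,
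\]
because the integrand is decreasing. The integral equals $(1+\delta)\log(1+\delta)-\delta\log\delta$.
\end{proof}

Let $m>0$ and $s>-m$. We call $(Z,m,s)$ \emph{admissible} in dimension $n$ if, on every manifold of that dimension, (\ref{standing}) together with
\begin{equation}\label{Kineq}
\wt\Delta K\leq1+a\max\{K,-m\}^{2}
\end{equation}
implies $K\geq s$.

\begin{lemma}\label{adm}
\begin{enumerate}
\item For every $n\geq5$ and small $m>0$, the triple $(\frac{n+10}{2},m,m)$ is admissible.
\item If $0<\alpha<\pi$, there are $m$ and $s$ such that $(\frac{n}{8\alpha},m,s)$ is admissible for all large $n$. If $\alpha<\frac\pi2$, we can take $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma \ref{Moser} with $f(t)=1+a\max\{t,m\}^{2}$, $\ell=1$ and $d=0$. The right side of (\ref{sup}) is at most $\frac{e(n+8)}{8(Z-1)}=\frac e4$. As $m\to0$, Jensen's inequality gives
\[
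\Psi(m)\to\int_{0}^{1}\frac{dt}{1+at^{2}}\geq\frac{1}{1+a/3}\geq\frac{15}{22}>\frac e4 .
\]
Since $\Psi$ is decreasing, $\min K>m$ for small $m$.

For (2), choose $s$ with $\frac\pi2-\arctan s>\alpha$, taking $s>0$ if $\alpha<\frac\pi2$. Then choose $m>|s|$ with $\arctan m-\arctan s>\alpha$. Take $f(t)=1+a\max\{t,-m\}^{2}$ and $\ell=m$. We have $f'<0$ only on $(-m,0)$, where $\Psi\leq\pi$, so we can take $d=3\pi m$. As $n\to\infty$, the right side of (\ref{sup}) tends to $\alpha$, while $\Psi(s)\to\arctan m-\arctan s$. Hence $\min K>s$ for large $n$.
\end{proof}

\section{Existence and uniqueness of solutions}\label{sec3}

All our existence statements come from the following criterion.

\begin{proposition}\label{exist}
Let $(Z,m,s)$ be admissible in dimension $n$. Suppose $Y(g)>0$ and
\begin{equation}\label{crit}
Y_{4}(g)>-\frac{(n-4)\theta}{n}\frac{y^{2}}{Z^{2}}=-\frac{(n-2)(n-4)^{2}}{16n(n-1)^{2}Z^{2}}\,Y(g)^{2}.
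\end{equation}
Then there is a conformal metric with constant $Q$ curvature. If $s>0$, it can be chosen with positive scalar curvature.
\end{proposition}

\begin{proof}
We keep the relation $u=v^{\theta}$ throughout. For small $\eta>0$ let
\[
F(u)=E(u)+\frac{(n-4)\theta}{n}\int_{M}u^{p+1}d\mu-2\theta\eta\int_{M}u\,d\mu .
\]
Its Euler--Lagrange equation is
\begin{equation}\label{EL}
Pu=\theta(\eta-u^{p}).
\end{equation}
Let $\lambda_{1}$ be the first eigenvalue of $L$. For $N\geq N_{0}=\lambda_{1}+1$ define
\[
\mathcal A_{N}=\Big\{v^{\theta}:v\in X,\ v>0,\ -mv^{\frac{n+2}{n-2}}\leq Lv\leq Nv\Big\},\qquad\Lambda(N)=\inf_{\mathcal A_{N}}F.
\]
Taking for $v$ a small first eigenfunction of $L$ shows $\Lambda(N)\leq\Lambda(N_{0})<0$. Constants $c,C>0$ below are independent of $N$ and $\eta$, unless a subscript says otherwise.

\emph{Step 1. Existence of a constrained minimizer.} If $F(u)<0$, then $x=\|u\|_{p+1}$ satisfies $\frac{(n-4)\theta}{n}x^{p}+Y_{4}(g)x\leq C\eta$. By (\ref{crit}), for all small $\eta$ the volume $V$ of $u^{\frac{4}{n-4}}g$ satisfies
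\begin{equation}\label{vol}
V^{\frac4n}=x^{p-1}\leq\frac{y^{2}}{Z^{2}}.
\end{equation}
G\aa rding's inequality
\begin{equation}\label{Gar}
E(u)\geq c\|u\|_{H^{2}}^{2}-C\|u\|_{2}^{2}
\end{equation}
then gives $\|u\|_{H^{2}}\leq C$ and $\Lambda(N)\geq-C$. It also gives $\|u\|_{2}\geq c_{\eta}>0$ when $F(u)\leq\frac12\Lambda(N_{0})$.

Suppose in addition that $u\in\mathcal A_{N}$. Then $-\Delta v\leq CNv$. The local maximum estimate on balls of radius $cN^{-1/2}$, together with (\ref{vol}), gives $v^{\frac{4}{n-2}}\leq CN$. Hence $|\Delta v|\leq CNv$. The Harnack inequality and the gradient estimate on the same balls (see \cite{GT}) give $|\nabla v|^{2}\leq CNv^{2}$. In terms of $u$,
\begin{equation}\label{scale}
\frac{|\Delta u|}{u}+\frac{|\nabla u|^{2}}{u^{2}}\leq CN .
\end{equation}
For fixed $N$ and $\eta$, a minimizing sequence is therefore bounded in every $W^{2,q}$ and bounded away from zero. By weak lower semicontinuity, $\Lambda(N)$ is attained at some $u_{N}\in\mathcal A_{N}$.

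We also need a lower bound independent of $N$. If $v^{\theta}\in\mathcal A_{N}$ and $0<t\leq1$, then $\min\{v,t\}$ is a weak supersolution of $-\Delta+\max|S|+m$. By the weak Harnack inequality,
\begin{equation}\label{Har}
\inf_{M}v\geq c\int_{M}\min\{v,t\}\,d\mu\qquad(0<t\leq1).
\end{equation}
The family $\{u_{N}\}$ is precompact in $L^{2}$, and its closure does not contain $0$. Hence $u_{N}\geq c_{\eta}>0$ for all $N$.

\emph{Step 2. The lower constraint is not reached.} Write $u=u_{N}$ and $\wt g=u^{\frac{4}{n-4}}g$. There is a measurable function $\tau:M\to[0,1]$ with
\begin{equation}\label{tau}
Lv=\tau Nv-(1-\tau)mv^{\frac{n+2}{n-2}}.
\end{equation}
We have $\tau\not\equiv1$, since $v>0$ and $N>\lambda_{1}$. The linearization of (\ref{tau}) in the direction $v\varphi$, divided by $v^{\frac{n+2}{n-2}}$, is
\[
-\wt\Delta\varphi+b\varphi,\qquad b=\frac{4m}{n-2}(1-\tau).
\]
As $b\geq0$ and $b\not\equiv0$, this is an isomorphism $W^{2,q}\to L^{q}$ for $q>n$.

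Let $\tau':M\to[0,1]$ be measurable. By the implicit function theorem, equation (\ref{tau}) with $\tau+t(\tau'-\tau)$ in place of $\tau$ has a $C^{1}$ curve of positive solutions $v_{t}$ passing through $v$ at $t=0$. For small $t\geq0$ we have $v_{t}^{\theta}\in\mathcal A_{N}$. The derivative at $t=0$ is $v\varphi$, where
\[
(-\wt\Delta+b)\varphi=(\tau'-\tau)\big(Nv^{-\frac{4}{n-2}}+m\big).
\]
Minimality, the identity $E(u,u\varphi)=\wt E(1,\varphi)$ and (\ref{weakE}) give
\[
0\leq\frac{1}{2\theta^{2}}\frac{d}{dt}\Big|_{t=0}F(v_{t}^{\theta})=\int_{M}\big(-\wt S\wt\Delta\varphi+h\varphi\big)d\wt\mu,
\]
where
\[
h=1+a\wt S^{2}-(n-2)|\wt B|^{2}-\eta u^{-p}.
\]
The function $h$ lies in every $L^{q}$, so there is a unique $K\in X$ with
\begin{equation}\label{Kdef}
\wt\Delta K=h+b(K-\wt S).
\end{equation}
After an integration by parts, the variational inequality becomes
\[
\int_{M}(\wt S-K)(\tau'-\tau)\big(Nv^{-\frac{4}{n-2}}+m\big)d\wt\mu\geq0 .
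\]
Since $\tau'$ is arbitrary, $\tau=0$ almost everywhere on $\{\wt S>K\}$ and $\tau=1$ almost everywhere on $\{\wt S<K\}$. Consequently
\[
\wt S=\min\Big\{\max\{K,-m\},\,Nv^{-\frac{4}{n-2}}\Big\},\qquad b(K-\wt S)\leq0 .
\]
In particular $\wt S\leq K^{+}$ and $\wt S^{2}\leq\max\{K,-m\}^{2}$. So (\ref{vol}) and (\ref{Kdef}) imply (\ref{standing}) and (\ref{Kineq}). By admissibility $K\geq s$, and thus
\begin{equation}\label{inactive}
\wt S\geq\min\big\{s,Nv^{-\frac{4}{n-2}}\big\}\geq\min\{s,0\}>-m .
\end{equation}

\emph{Step 3. Removal of the upper constraint.} We use a version of Struwe's monotonicity argument \cite{St}. The function $\Lambda$ is bounded and nonincreasing, so $\int_{N_{0}}^{\infty}|\Lambda'|<\infty$. Hence there are points of differentiability $N_{i}\to\infty$ with $N_{i}\Lambda'(N_{i})\to0$.

Let $\psi\in C^{\infty}(M)$. We have
\[
\frac{Lv}{v}=S-\frac1\theta\frac{\Delta u}{u}-\frac{1-\theta}{\theta^{2}}\frac{|\nabla u|^{2}}{u^{2}}.
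\]
By (\ref{scale}) and $u_{N}\geq c_{\eta}$, replacing $u_{N}$ by $u_{N}+t\psi$ changes this quantity by at most $C_{\eta,\psi}N|t|$ for small $|t|$. By (\ref{inactive}), the lower constraint still holds for small $|t|$. Therefore
\[
F(u_{N}+t\psi)-F(u_{N})\geq\Lambda\big(N+C_{\eta,\psi}N|t|\big)-\Lambda(N).
\]
Letting $t\to0$ from both sides gives
\[
|F'(u_{N_{i}})\psi|\leq C_{\eta,\psi}N_{i}|\Lambda'(N_{i})|\to0 .
\]
A subsequence of $u_{N_{i}}$ converges weakly in $H^{2}$, almost everywhere, and strongly in $L^{q}$ for $q<p+1$. Its limit $u_{\eta}\geq c_{\eta}$ is a weak solution of (\ref{EL}) and satisfies (\ref{vol}) and (\ref{Har}). If $s>0$, then (\ref{inactive}) and Fatou's lemma give, in the sense of distributions,
\begin{equation}\label{lowS}
Lv_{\eta}\geq s\,v_{\eta}^{\frac{n+2}{n-2}}.
\end{equation}

\emph{Step 4. The limit $\eta\to0$.} Let $\rho=\|u_{\eta}\|_{2}\leq C$. Testing (\ref{EL}) with $1$ and using (\ref{vol}) gives $\eta\leq C\|u_{\eta}\|_{H^{2}}$. Testing with $u_{\eta}$ gives $E(u_{\eta})\leq C\eta\rho$. By (\ref{Gar}) it follows that $\|u_{\eta}\|_{H^{2}}+\eta\leq C\rho$.

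Along a sequence $\eta\to0$ we may thus assume $\rho\to\rho_{0}$, $\eta/\rho\to\eta_{0}$ and $u_{\eta}/\rho\rightharpoonup\bar u$ in $H^{2}$. Then $\|\bar u\|_{2}=1$ and
\[
P\bar u=\theta\big(\eta_{0}-\rho_{0}^{p-1}\bar u^{p}\big),\qquad\eta_{0}\rho_{0}=0 .
\]
Applying (\ref{Har}) with $t=\min\{\rho^{1/\theta},1\}$ shows $\inf\bar u>0$.

If $\rho_{0}=0$, then $\bar u$ is smooth and defines a metric with $Q\equiv0$ or $Q>0$. In the second case (HY) gives a conformal metric with $Q\equiv1$. In both cases the scalar curvature is positive by Proposition \ref{pos}.

If $\rho_{0}>0$, then $u=\rho_{0}\bar u$ solves $Pu=-\theta u^{p}$. An $H^{2}$ weak solution of $Pu=fu$ with $f\in L^{n/4}$ belongs to every $L^{q}$, $q<\infty$ (see \cite{V,DHL,ER}). Since $\inf u>0$, bootstrapping shows that $u$ is smooth. It defines a metric with constant negative $Q$ curvature. When $s>0$, (\ref{lowS}) passes to the limit and shows that the scalar curvature is positive.
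\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $Z=\frac{n+10}{2}\leq\frac{3n}{2}$ we have
\[
\frac{(n-2)(n-4)^{2}}{16n(n-1)^{2}Z^{2}}\geq\frac{(n-2)(n-4)}{(n-1)^{2}}\cdot\frac{n-4}{36n^{3}}\geq\frac{n-4}{192n^{3}}.
\]
By Lemma \ref{adm} and Proposition \ref{exist}, we may assume that $g$ itself has constant $Q$ curvature and $R>0$.

If $Q>0$, Proposition \ref{pos} gives $P>0$, that is, $Y_{4}(g)>0$. Then (1) follows from (HY) and the last assertion of Proposition \ref{pos}.

Suppose $Q\leq0$, and let $V=\mu(M)$. The constant test function gives $Y_{4}(g)\leq\frac{n-4}{2}QV^{4/n}$. So (\ref{hypY}) implies (\ref{hypQ}), and Proposition \ref{pos} applies to $g$. Hence
\[
E(\varphi)=E_{0}(\varphi)+\frac{n-4}{2}Q\|\varphi\|_{2}^{2}\geq\frac{n-4}{2}QV^{\frac4n}\|\varphi\|_{p+1}^{2},
\]
with equality exactly for constant $\varphi$. This proves (1).

Now let $u$ be any solution of (\ref{main}). Integration shows that $\lambda$ has the sign of $Q$, so after scaling $\lambda=\frac{n-4}{2}Q\leq0$. Then
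\[
E_{0}(u)=E_{0}(u,u-1)=\lambda\int_{M}(u^{p}-u)(u-1)\,d\mu\leq0 .
\]
Thus $u$ is constant, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The assertions about $P-\frac{n-4}{2}Q$ follow from Proposition \ref{pos}. With H\"older's inequality they give $Y_{4}(g)\geq-\frac{n-4}{2}\|Q^{-}\|_{n/4}$. So (\ref{hypY}) holds and Theorem \ref{thm2} applies.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm3}]
Theorem \ref{thm2} gives $\kappa_{n}\geq\kappa_{n}^{*}>0$. For $Z=\frac{n}{8\alpha}$, the coefficient of $-Y(g)^{2}$ in (\ref{crit}) is $(4\alpha^{2}+o(1))n^{-2}$. Apply Lemma \ref{adm} and Proposition \ref{exist}, and let $\alpha$ increase to $\pi$, respectively to $\frac\pi2$. We obtain
\[
\liminf_{n\to\infty}n^{2}\kappa_{n}\geq4\pi^{2},\qquad\liminf_{n\to\infty}n^{2}\kappa_{n}^{*}\geq\pi^{2}.\qedhere
\]
\end{proof}

\section{Some examples on the sphere}\label{sec4}

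Let $g_{0}$ be the round metric on $\Sn$, with measure $\mu$, and let $\Sigma$ be the equator. For $\gamma>0$ put
\[
\mathcal E_{\gamma}(\varphi,\psi)=E_{g_{0}}(\varphi,\psi)-\gamma\int_{\Sigma}\varphi\psi .
\]
We first show that $\mathcal E_{\gamma}$ is a limit of Paneitz forms. Then we choose $\gamma$ so that the solution of the limiting equation just fails to be positive, or just fails to have positive scalar curvature.

\subsection{Concentration of Ricci curvature on the equator}

\begin{lemma}\label{layer}
For each $\gamma>0$ there are smooth metrics $g_{i}$ on $\Sn$ with measure $\mu$, equal to $g_{0}$ outside the $\frac1i$ neighborhood of $\Sigma$, such that
\begin{enumerate}
\item $g_{i}\to g_{0}$ in $C^{1}$ and $R_{g_{i}}\to n(n-1)$ uniformly, so $Y(g_{i})\to Y(g_{0})$;
\item $E_{g_{i}}\to\mathcal E_{\gamma}$ in the norm of bilinear forms on $W^{2,q}\times W^{2,\frac{q}{q-1}}$, for every $1<q<\infty$.
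\end{enumerate}
\end{lemma}

\begin{proof}
Write $g_{0}=dt^{2}+\cos^{2}t\,g_{\Sigma}$. The bundle of trace free symmetric endomorphisms of $T\Sigma$ has rank larger than $\dim\Sigma$. So it has a smooth section $T$ with $|T|=1$. Choose $\xi\in C_{c}^{\infty}(-1,1)$ with $\frac{n-4}{(n-2)^{2}}\int(\xi'')^{2}=\gamma$, and let
\[
\xi_{i}(t)=i^{-\frac32}\xi(it),\qquad g_{i}=dt^{2}+\cos^{2}t\;g_{\Sigma}\big(e^{2\xi_{i}(t)T}\cdot,\cdot\big).
\]
The measure is unchanged because $T$ is trace free. In product coordinates, all derivatives of $g_{i}-g_{0}$ of order at most two tend to zero uniformly, except $\partial_{t}^{2}(g_{i}-g_{0})=2\xi_{i}''T+o(1)$. Here the index of $T$ is lowered by $g_{0}$. Since $\xi_{i}\xi_{i}''\to0$ uniformly and $T$ is trace free, the coordinate formula for the Ricci tensor gives $Rc_{g_{i}}=Rc_{g_{0}}-\xi_{i}''T+o(1)$. This proves (1), and shows that
\[
B_{g_{i}}=-\frac{\xi_{i}''}{n-2}T+o(1),\qquad|B_{g_{i}}|^{2}=\frac{(\xi_{i}'')^{2}}{(n-2)^{2}}+o(1)\big(1+|\xi_{i}''|\big).
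\]

Let $\varphi,\psi$ lie in the unit balls of the two spaces in (2). By the trace theorem, the integrals of $(|\varphi|+|\nabla\varphi|)(|\psi|+|\nabla\psi|)$ over the slices $\{t=\text{const}\}$, $|t|\leq1$, are uniformly bounded. In particular the slice integral of $\varphi\psi$ is uniformly Lipschitz in $t$. We also have $\int|\xi_{i}''|dt\to0$ and $\int(\xi_{i}'')^{2}dt=\int(\xi'')^{2}dt$. So (\ref{weakE}) gives, uniformly in $\varphi$ and $\psi$,
\[
E_{g_{i}}(\varphi,\psi)=E_{g_{0}}(\varphi,\psi)-\frac{n-4}{(n-2)^{2}}\int(\xi_{i}'')^{2}\varphi\psi\,d\mu+o(1)=\mathcal E_{\gamma}(\varphi,\psi)+o(1).\qedhere
\]
\end{proof}

\subsection{The limiting equation}
Let $U$ be a radial $C^{4}$ solution of
\begin{equation}\label{ODE}
\Delta^{2}U=-|U|^{p-1}U
\end{equation}
on the ball $\{r\leq r_{0}\}\subset\mathbb R^{n}$, with $U(r_{0})>0$ and $(r^{\frac{n-4}{2}}U)'(r_{0})=0$. Identify the ball with a hemisphere by $g_{0}=\big(\frac{2r_{0}}{r_{0}^{2}+r^{2}}\big)^{2}dx^{2}$, and let
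\[
u=\Big(\frac{r_{0}^{2}+r^{2}}{2r_{0}}\Big)^{\frac{n-4}{2}}U.
\]
The normal derivative of $u$ vanishes on $\Sigma$. Hence its even extension to $\Sn$ is $C^{2}$, and its third normal derivative has a constant jump across $\Sigma$. So for some constant $\gamma$,
\begin{equation}\label{limit}
\mathcal E_{\gamma}(u,\varphi)+\int|u|^{p-1}u\varphi\,d\mu=0\qquad\text{for all }\varphi\in H^{2}(\Sn).
\end{equation}
Taking $\varphi=u$ shows $\gamma>0$. We call $(u,\gamma)$ the \emph{double} of $(U,r_{0})$.

\begin{lemma}\label{ground}
The form $\mathcal D(\varphi)=\mathcal E_{\gamma}(\varphi)+\int|u|^{p-1}\varphi^{2}d\mu$ is nonnegative and vanishes only on the multiples of $u$. Consequently the metrics of Lemma \ref{layer} satisfy $Y_{4}(g_{i})\to-\|u\|_{p+1}^{p-1}$.
\end{lemma}

\begin{proof}
By (\ref{limit}), $\mathcal D(u,\cdot)=0$. A rotationally symmetric $\varphi$ is a multiple of $u$ plus a function $\varphi_{1}$ vanishing on $\Sigma$. Then $\mathcal D(\varphi)=\mathcal D(\varphi_{1})\geq E_{g_{0}}(\varphi_{1})$, which is positive unless $\varphi_{1}=0$.

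For general $\varphi$, pass conformally to the cylinder $\mathbb R\times\mathbb S^{n-1}$ and expand in spherical harmonics. The form $\mathcal D$ splits accordingly. On harmonics of degree $l$, the Paneitz operator of the cylinder is
\[
\Big(-\partial_{t}^{2}+\big(l+\tfrac n2\big)^{2}\Big)\Big(-\partial_{t}^{2}+\big(l+\tfrac{n-4}{2}\big)^{2}\Big).
\]
Its quadratic form on $H^{2}(\mathbb R)$ is strictly increasing in $l$, and the other terms of $\mathcal D$ do not depend on $l$. Thus $\mathcal D$ is positive on each component with $l\geq1$.

H\"older's inequality now gives $\mathcal E_{\gamma}(\varphi)\geq-\|u\|_{p+1}^{p-1}\|\varphi\|_{p+1}^{2}$, with equality at $u$. The last assertion follows from the norm convergence of the forms, since (\ref{Gar}) holds for $\mathcal E_{\gamma}$ and hence uniformly for $E_{g_{i}}$.
\end{proof}

A \emph{nonnegative solution} for a form $\mathcal E$ will mean a pair $(w,\lambda)$ with $w\in H^{2}\setminus\{0\}$, $w\geq0$, $\lambda\geq0$ and
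\[
\mathcal E(w,\varphi)+\lambda\int w^{p}\varphi\,d\mu=0\qquad\text{for all }\varphi\in H^{2}(\Sn).
\]

\begin{lemma}\label{nonneg}
\begin{enumerate}
\item Suppose $\mathcal E^{(i)}\to\mathcal E_{\gamma}$ in norm on $H^{2}$, and $(w_{i},\lambda_{i})$ are nonnegative solutions for $\mathcal E^{(i)}$ with $\|w_{i}\|_{2}=1$. Then a subsequence converges, weakly in $H^{2}\times\mathbb R$, to a nonnegative solution for $\mathcal E_{\gamma}$.
\item If $(u,\gamma)$ is a double with $u>0$ almost everywhere, then every nonnegative solution for $\mathcal E_{\gamma}$ satisfies $\lambda^{\frac{1}{p-1}}w=u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the inequality $\mathcal E^{(i)}(w_{i})\leq0$ and (\ref{Gar}) bound $w_{i}$ in $H^{2}$. Then $\lambda_{i}\int w_{i}^{p+1}$ is bounded, and so is $\lambda_{i}$. We pass to the limit using strong convergence in $L^{2}$ and $L^{p}$.

For (2), testing the two equations against each other gives $\lambda\int w^{p}u=\int u^{p}w>0$. So we may scale $w$ to make $\lambda=1$. Then
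\[
\mathcal D(w-u)=\mathcal D(w,w-u)=\int(u^{p-1}-w^{p-1})\,w\,(w-u)\,d\mu\leq0 .
\]
By Lemma \ref{ground}, $w$ is a multiple of $u$, and the equation forces $w=u$.
\end{proof}

\subsection{Proof of the upper bounds in Theorem \ref{thm3}}
We use the radial solutions of (\ref{ODE}) with initial values
\[
\text{(I)}\quad U(0)=0,\ \Delta U(0)=1;\qquad\qquad\text{(II)}\quad U(0)=1,\ \Delta U(0)=\frac1n .
\]
In both cases $U>0$ for small $r>0$. As long as $U$ is positive, $\Delta U$ decreases and
\begin{equation}\label{Ubound}
U\leq U(0)+\Delta U(0)\frac{r^{2}}{2n},
\end{equation}
so the solution can be continued.

We claim that $U$ has a first positive zero $r_{1}$. Suppose not. If $\Delta U$ is ever negative, then $U\to-\infty$, which is impossible. Otherwise $U$ increases, so $\Delta^{2}U\leq-c<0$ for $r\geq1$, and $\Delta U$ becomes negative after all.

For any maximum point $r_{0}$ of $r^{\frac{n-4}{2}}U$ on $[0,r_{1}]$, we can form the double $(u,\gamma)$ of $(U,r_{0})$. The function $u$ is positive except, in case (I), at the two poles.

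\emph{Case} (I). Let $U_{j}$ be the radial solution with $U_{j}(0)=-\frac1j$ and $\Delta U_{j}(0)=1$. Then $U_{j}\to U$ in $C^{3}$ on $\{r\leq r_{1}\}$. Along a subsequence, maximum points of $r^{\frac{n-4}{2}}U_{j}$ on $[0,r_{1}]$ converge to a maximum point $r_{0}$ of $r^{\frac{n-4}{2}}U$. The corresponding doubles satisfy $u_{j}\to u$ uniformly and $\gamma_{j}\to\gamma$. Each $u_{j}$ is negative near the poles.

We claim that $\mathcal E_{\gamma_{j}}$ has no nonnegative solution for large $j$. Otherwise Lemma \ref{nonneg} gives, after scaling and passing to a subsequence, nonnegative solutions $(w_{j},1)$ with $w_{j}\to u$ almost everywhere. Since $w_{j}\neq u_{j}$, we can set $\varphi_{j}=(w_{j}-u_{j})/\|w_{j}-u_{j}\|_{2}$. Subtracting the equations gives
\[
\mathcal E_{\gamma_{j}}(\varphi_{j})+\int b_{j}\varphi_{j}^{2}\,d\mu=0,\qquad b_{j}=p\int_{0}^{1}|u_{j}+t(w_{j}-u_{j})|^{p-1}dt\geq0 .
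\]
So $\varphi_{j}$ is bounded in $H^{2}$, and a subsequence converges weakly and almost everywhere to some $\varphi$ with $\|\varphi\|_{2}=1$. Lower semicontinuity and Fatou's lemma give
\[
\mathcal D(\varphi)+(p-1)\int u^{p-1}\varphi^{2}d\mu\leq0 .
\]
This contradicts Lemma \ref{ground} and proves the claim.

Fix a large $j$ and take the metrics $g_{i}$ of Lemma \ref{layer} for $\gamma_{j}$. By Lemma \ref{nonneg}(1), for large $i$ the class of $g_{i}$ contains no metric with constant $Q\leq0$. Since $Y_{4}(g_{i})<0<Y(g_{i})$, Proposition \ref{pos} excludes $Q>0$ as well. Letting $i\to\infty$ and then $j\to\infty$, Lemmas \ref{layer} and \ref{ground} give
\begin{equation}\label{up1}
\kappa_{n}\leq\frac{\|u\|_{p+1}^{p-1}}{Y(g_{0})^{2}}<\infty\qquad\text{in case (I)}.
\end{equation}

\emph{Case} (II). Here $\Delta(U^{1/\theta})(0)>0$, so $L_{g_{0}}u^{1/\theta}<0$ near the poles. Take the metrics $g_{i}$ for $\gamma$. Suppose infinitely many of them have a conformal metric $w_{i}^{\frac{4}{n-4}}g_{i}$ with constant $Q$ curvature and positive scalar curvature. As above, the constant cannot be positive for large $i$. By Lemma \ref{nonneg}, after scaling, a subsequence of $w_{i}$ converges weakly in $H^{2}$ to $u$. Then $w_{i}^{1/\theta}\to u^{1/\theta}$ in $L^{1}$. Since $g_{i}=g_{0}$ near the poles, we get $L_{g_{0}}u^{1/\theta}\geq0$ there, a contradiction. Hence
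\begin{equation}\label{up2}
\kappa_{n}^{*}\leq\frac{\|u\|_{p+1}^{p-1}}{Y(g_{0})^{2}}\qquad\text{in case (II)}.
\end{equation}

\emph{The limit $n\to\infty$.} Regard $U$ and $G=\Delta U$ as functions of $t=\frac{r^{2}}{2n}$, and let $t_{1}=\frac{r_{1}^{2}}{2n}$. By the divergence theorem, on $[0,t_{1}]$ we have
\[
U'(t)=\int_{0}^{1}G\big(tx^{\frac2n}\big)dx,\qquad G'(t)=-\int_{0}^{1}U^{p}\big(tx^{\frac2n}\big)dx .
\]
On $[0,\min\{t_{1},4\}]$, (\ref{Ubound}) gives $0\leq U\leq4$. So $U$ and $G$ are uniformly Lipschitz there. As $n\to\infty$ we have $p\to1$, and every subsequential limit solves $U'=G$, $G'=-U$. The limit of $U$ is therefore $\sin t$ in case (I) and $\cos t$ in case (II). Since it is nonnegative,
\[
\limsup_{n\to\infty}t_{1}\leq\pi\ \text{ in case (I)},\qquad\limsup_{n\to\infty}t_{1}\leq\frac\pi2\ \text{ in case (II)}.
\]
Let $\omega_{n}$ be the volume of the unit ball in $\mathbb R^{n}$. We have $2\omega_{n}\leq|\Sn|$ and $Y(g_{0})=n(n-1)|\Sn|^{2/n}$. For large $n$ it follows that
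\[
\frac{\|u\|_{p+1}^{p-1}}{Y(g_{0})^{2}}=\frac{\big(2\int_{r\leq r_{0}}U^{p+1}dx\big)^{4/n}}{n^{2}(n-1)^{2}|\Sn|^{4/n}}\leq\frac{4^{p-1}r_{1}^{4}}{n^{2}(n-1)^{2}}=\frac{4^{p}\,t_{1}^{2}}{(n-1)^{2}}.
\]
With (\ref{up1}) and (\ref{up2}), this gives $\limsup n^{2}\kappa_{n}\leq4\pi^{2}$ and $\limsup n^{2}\kappa_{n}^{*}\leq\pi^{2}$. Theorem \ref{thm3} is proved. \qed

\begin{remark}\label{order}
For large $n$, Theorem \ref{thm1} becomes false if $\frac{1}{100}$ is replaced by any fixed number greater than $8\pi^{2}$.

To see this, take $j$ and $g_{i}$ as in case (I). Let $\phi_{i}\in C^{4}$ be a first eigenfunction of $P_{g_{i}}+|u_{j}|^{p-1}$, with $\|\phi_{i}\|_{2}=\|u_{j}\|_{2}$. By Lemma \ref{ground}, its eigenvalue tends to $0$ and, with the right sign, $\phi_{i}\rightharpoonup u_{j}$ in $H^{2}$. The surface term of $\mathcal E_{\gamma}$ is of lower order, so Lemma \ref{layer}(2) gives
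\[
\|\phi\|_{W^{2,q}}\leq C\|P_{g_{i}}\phi\|_{W^{-2,q}}+C\|\phi\|_{2}
\]
uniformly for large $i$. Hence $\phi_{i}\to u_{j}$ uniformly.

Fix a smooth $\chi\geq0$ equal to $1$ near the poles and to $0$ near $\Sigma$, and let $w=\phi_{i}+\delta\chi$ with $\delta>0$. As $i\to\infty$ and then $j\to\infty$, we have uniformly
\[
w\to u+\delta\chi>0,\qquad P_{g_{i}}w\to-u^{p}+\delta P_{g_{0}}\chi .
\]
Since $P_{g_{0}}\chi>0$ near the poles, eventually $(P_{g_{i}}w/w)^{-}\leq u^{p-1}+C\delta$. After smoothing $w$ in $C^{4}$, the metric $w^{\frac{4}{n-4}}g_{i}$ satisfies
\[
\frac{n-4}{2}\|Q^{-}\|_{\frac n4}\leq\|u\|_{p+1}^{p-1}+C\delta ,
\]
and its class contains no metric with constant $Q$ curvature. For small $\delta$, the bound for $\|u\|_{p+1}$ above gives the assertion.
\end{remark}

\end{document}
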